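\documentclass[11pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\tn{|\!|\!|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large A Dimension-Free Maximal Inequality and Heat Flows\\ on Metric Measure Spaces
\footnotetext{\hspace{-0.35cm}
2020 \emph{Mathematics Subject Classification}. Primary 42B25; Secondary 53C23, 58J35.
\endgraf
{\it Key words and phrases}. Hardy--Littlewood maximal function, dimension-free estimate, Ricci curvature, Harnack inequality, heat flow.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{11cm}\small
{\noindent{\bf Abstract} Let $(X,d,\mu)$ be a non-collapsed $RCD(K,N)$ space, for instance a complete $N$-manifold with Ricci curvature at least $K$. We show that the centered Hardy--Littlewood maximal operator, normalized by the volume of balls in the model space, is bounded on $L^p(X)$ for every $p>1$, with a constant that depends on $p$ alone. Consequently, Stein's dimension-free maximal theorem for Euclidean balls extends to all manifolds with non-negative Ricci curvature and maximal volume growth, with a constant that depends only on $p$ and the asymptotic volume ratio. The proof rests on the Laplacian comparison theorem, maximal regularity of the heat flow and the Li--Yau Harnack inequality.}
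\end{minipage}
\end{center}

\section{Introduction}
\hskip\parindent Since the work of Li and Yau \cite{ly86}, much of the analysis on spaces with a lower Ricci bound has passed through a comparison between the heat flow $H_t$ and averages over balls. On $RCD$ spaces, the Li--Yau inequality and the resulting Harnack inequality were obtained by Garofalo and Mondino \cite{gm14} for finite measures and by Jiang \cite{j15} in general. Jiang also derived $L^p$ mapping properties of the heat flow and the large time behavior of the heat kernel under maximal volume growth. For a recent theory without curvature assumptions, see Baudoin and Yang \cite{by26}.

The constants in the pointwise comparison between heat kernels and balls deteriorate with the dimension. The heat flow itself, however, satisfies a maximal inequality in which the dimension does not appear. This article asks whether the same is true of the centered Hardy--Littlewood operator
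$$Mf(x):=\sup_{r>0}\frac1{\mu(B(x,r))}\int_{B(x,r)}|f|\,d\mu .$$

On $\rr^N$ the answer is a theorem of Stein \cite{s82,ss83}: for each $p>1$ the norm of $M$ on $L^p(\rr^N)$ is bounded independently of $N$. Bourgain \cite{b86} and Carbery \cite{c86} treated the balls of arbitrary norms for $p>3/2$. Beyond normed spaces, dimension-free bounds were proved by Zienkiewicz \cite{z05} on Heisenberg groups and by H.-Q. Li \cite{l13} on hyperbolic spaces. These proofs rely on the Fourier transform, on a large group of isometries or on explicit kernels. Covering arguments need no symmetry, but the bounds they give grow with the dimension; see \cite{ss83} and Naor and Tao \cite{nt10}. To our knowledge, no dimension-free bound has been derived from a curvature inequality.

Our main result provides one. Let $K\in\rr$ and $N\in[2,\infty)$, and let $\mathrm{sn}$ solve $\mathrm{sn}''+\frac K{N-1}\mathrm{sn}=0$ with $\mathrm{sn}(0)=0$ and $\mathrm{sn}'(0)=1$. The spheres and balls of the model space have measure
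$$\sigma(r):=N\omega_N\,\mathrm{sn}(r)^{N-1},\qquad V(r):=\int_0^r\sigma ,$$
where $\omega_N=\pi^{N/2}/\Gamma(1+N/2)$. If $K>0$, then $V$ is extended as a constant beyond the first positive zero of $\mathrm{sn}$.

\begin{thm}[Dimension-Free Maximal Inequality]\label{main}
For each $p\in(1,\infty)$ there is a constant $C_p$, depending only on $p$, with the following property. Let $(X,d,\mu)$ be an $RCD(K,N)$ space with $K\in\rr$ and $N\in[2,\infty)$. Let $\rho\ge0$, and assume that
\begin{equation}\label{vol}
\mu(B(x,r))\le V(r)\qquad\text{for all }x\in X\text{ and }r>\rho .
\end{equation}
Then, for every $f\in L^p(X)$,
\begin{equation}\label{maxineq}
\Big\|\sup_{r>\rho}\frac1{V(r)}\int_{B(\cdot,r)}|f|\,d\mu\Big\|_{L^p(X)}\le C_p\|f\|_{L^p(X)} .
\end{equation}
\end{thm}

By Bishop's inequality, \eqref{vol} holds with $\rho=0$ on every complete $N$-dimensional Riemannian manifold with $\mathrm{Ric}\ge K$. It also holds on every non-collapsed $RCD(K,N)$ space, that is, whenever $\mu=\mathcal H^N$; see \cite{dg18}. On these spaces \eqref{maxineq} therefore requires no further assumption. Combined with the Bishop--Gromov inequality, it gives the following extension of Stein's theorem.

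\begin{cor}\label{cor1}
Let $1\le q<p<\infty$, $N\ge2$ and $\theta\in(0,1]$. Assume that $(X,d,\mathcal H^N)$ is either

{\rm (i)} an $RCD(0,N)$ space with $\lim_{r\to\infty}\mathcal H^N(B(x_0,r))/(\omega_Nr^N)\ge\theta$ for some $x_0\in X$; or

{\rm (ii)} an $RCD(N-1,N)$ space with $\mathcal H^N(X)\ge\theta\,\mathcal H^N(\mathbb S^N)$.

\noindent Then
$$\|Mf\|_{L^p(X)}\le C_{p,q}\,\theta^{-1/q}\|f\|_{L^p(X)},$$
where $C_{p,q}$ depends only on $p$ and $q$.
\end{cor}

Some hypothesis on the volume is necessary here. Without one, the norm of $M$ can grow exponentially with $N$; see Remark \ref{ball}. We make no claim about the weak type $(1,1)$ constant.

We now describe the proof. In the model spaces, ball averages solve an Euler--Poisson--Darboux equation. They are therefore functions of the Laplacian and can be compared with a semigroup by spectral methods. Under a Ricci bound only an inequality survives. In the variable $s=\log V(r)$, the normalized averages $A(s)$ of a function $f\ge0$ satisfy
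\begin{equation}\label{telegraph}
\partial_s^2A+\partial_sA\le a(s)\Delta A,\qquad a=(V/\sigma)^2 .
\end{equation}
If the term $\partial_s^2A$ were absent, the maximum principle would bound $A$ by the heat flow, as in the comparison theorem of Cheeger and Yau \cite{cy81}. But \eqref{telegraph} is hyperbolic and has no maximum principle.

To remove this obstacle we convolve $A$ in $s$ with a non-negative function whose Fourier transform is supported in a small interval. This preserves the direction of \eqref{telegraph}, and the convolution still dominates a multiple of $A$. We then show that every non-negative subsolution of the heat equation is close, in space-time $L^p$ norm, to a function whose time derivative lies in $L^p$. For a band-limited function, this estimate is strong enough to absorb the second derivative.

This argument handles any range of radii whose endpoints differ by a fixed power of $N$. The idea of reducing a maximal inequality to such ranges is due to Naor and Tao \cite{nt10}, who used random martingales. We carry out the reduction by a stopping time for the heat flow. Here we use the Harnack inequality of \cite{j15}, whose explicit form keeps the constants independent of $N$.

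Section 2 collects the known results that we need. Section 3 contains estimates for the model spaces and the proof of \eqref{telegraph}. Subsolutions of the heat equation are studied in Section 4. Theorem \ref{main} is proved in Section 5, and Corollary \ref{cor1} in Section 6.

Throughout, $C$ and $c$ are positive absolute constants that may change between occurrences, and letters in a subscript list all the parameters on which a constant depends. In particular, no constant depends on $N$, $K$ or $X$. Balls are open, $\|\cdot\|_p$ is the norm of $L^p(X)$, and $p'=p/(p-1)$. For $F:\rr\to L^p(X)$ we write
$$\tn F\tn:=\Big(\int_\rr\|F(s)\|_p^p\,ds\Big)^{1/p}.$$
The supremum of a continuous $L^p(X)$-valued function is taken over rational values of the parameter.

\section{Preliminaries}
\hskip\parindent We assume that $(X,d)$ is complete and separable and that $\mu$ has full support. For the $RCD(K,N)$ condition and its calculus we refer to \cite{eks15,g15}. The condition implies the condition $RCD^\ast(K,N)$ used in \cite{j15}. Replacing $(d,\mu)$ by $(\epsilon d,\epsilon^N\mu)$, we may and do assume that
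$$K=\kappa(N-1),\qquad\kappa\in\{-1,0,1\}.$$
We set $r_\ast:=\pi/2$ if $\kappa=1$ and $r_\ast:=\infty$ otherwise. On $(0,r_\ast)$ we put $m:=\sigma'/\sigma$.

\subsection{The heat flow on $L^p$}
\hskip\parindent The heat flow $H_t=e^{t\Delta}$ is a symmetric Markov semigroup. Hence, for $1<p<\infty$, it is an analytic contraction semigroup on $L^p(X)$, and the function $H^\ast f:=\sup_{t>0}H_t|f|$ satisfies
\begin{equation}\label{stein}
\|H^\ast f\|_p\le C_p\|f\|_p ;
\end{equation}
see Stein \cite{s70}. We also need Lamberton's theorem on maximal regularity \cite{la87}, which holds for every such semigroup.

\begin{thm}[Maximal Regularity]\label{mr}
For $1<p<\infty$ there is a constant $L_p$, depending only on $p$, with the following property. Let $g\in L^p(\rr\times X)$. Let $y:\rr\to L^p(X)$ be continuous, tend to $0$ at $-\infty$, and satisfy
$$y(t)=H_{t-t'}y(t')+\int_{t'}^tH_{t-\tau}g(\tau)\,d\tau\qquad(t'<t).$$
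Then $y$ is locally absolutely continuous, $y'=\Delta y+g$ for a.e. $t$, and
$$\int_{-\infty}^T\|y'(t)\|_p^p\,dt\le L_p^p\int_{-\infty}^T\|g(t)\|_p^p\,dt\qquad\text{for all }T\in(-\infty,\infty].$$
\end{thm}

The theorem is usually stated on $(t',T)$ with $y(t')=0$, and the form above follows by letting $t'\to-\infty$. The constant cannot depend on the semigroup, since a direct sum of symmetric Markov semigroups is again one.

\subsection{Consequences of the curvature-dimension condition}
\hskip\parindent For $g,h\in L^p(X)$ we write $\Delta g\ge h$ if $\Delta H_\epsilon g\ge H_\epsilon h$ holds $\mu$-a.e. for every $\epsilon>0$.

\begin{thm}[Laplacian Comparison]\label{lap}
Let $k(r)=\eta(r^2)$, where $\eta\in C^2([0,\infty))$ is non-increasing and $k$ has compact support in $[0,r_\ast)$. Then, for each $y\in X$,
$$\Delta\big[k(d(\cdot,y))\big]\ge(k''+mk')(d(\cdot,y)).$$
\end{thm}

Indeed, Gigli \cite{g15} proved that $\Delta d^2\le2+2d\,m(d)$ in the sense of measures, where $d=d(\cdot,y)$. The chain rule gives the stated inequality in the sense of measures. One then tests it with $H_\epsilon\varphi$, where $\varphi\ge0$ is bounded and has bounded support.

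The next statement is contained in \cite[Theorem 1.3]{j15}. For $\kappa\ge0$ use the case $K=0$ there. For $\kappa=-1$ note that $t\mapsto1-e^{2Kt/3}$ is concave and vanishes at $0$.

\begin{thm}[Harnack Inequality]\label{harnack}
For $0\le f\in L^p(X)$, $0<t_1<t_2$ and $x,y\in X$,
$$H_{t_1}f(y)\le H_{t_2}f(x)\Big(\frac{t_2}{t_1}\Big)^{N/2}\exp\Big\{\frac{e^{2Nt_2/3}d(x,y)^2}{4(t_2-t_1)}\Big\}.$$
\end{thm}

\begin{lem}\label{exit}
There is an absolute constant $C_1\ge1$ such that
$$H_t\mathbf 1_{B(y,\delta)}(y)\ge1-C_1Nt/\delta^2\qquad\text{for all }y\in X,\ t>0,\ 0<\delta\le1 .$$
\end{lem}
\begin{proof}
Let $k(r)=(1-r^2/\delta^2)_+^3$ and $\varphi=k(d(\cdot,y))$. For $r\le\delta$ we have
$$k''+mk'\ge-6\delta^{-2}(1+rm(r))\ge-C_1N\delta^{-2}.$$
By Theorem \ref{lap}, $H_t\varphi\ge\varphi-C_1Nt\delta^{-2}$ almost everywhere, and hence everywhere by continuity. It remains to note that $\varphi(y)=1$ and $\varphi\le\mathbf 1_{B(y,\delta)}$.
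\end{proof}

\section{Some a priori estimates for ball averages}
\hskip\parindent On $(0,r_\ast)$ we define
$$\ell(r):=\frac{V(r)}{\sigma(r)},\qquad s(r):=\log V(r),$$
so that $ds=dr/\ell$. We write $r(s)$ for the inverse function, and set $s_\ast:=s(r_\ast)\in\rr\cup\{\infty\}$ and $\kappa_+:=\max\{\kappa,0\}$.

\begin{lem}\label{model}
On $(0,r_\ast)$ the following hold.

{\rm (i)} $0\le\ell'\le1$ and $\ell'\le2/N+8\kappa_+N\ell^2$.

{\rm (ii)} $cr/N\le\ell(r)\le Cr/N$ for $r\le1$, and $V(r+r/N)\le CV(r)$ for $r\le1/2$.

{\rm (iii)} $N\ell^2\le\pi$ if $\kappa\ne0$.
\end{lem}
\begin{proof}
We have $\ell'=1-\ell m$. Since $m$ is positive and decreasing, $\sigma(r)=\int_0^r\sigma m\ge m(r)V(r)$. Thus $0\le\ell'\le1$ and $\ell\le1/m$.

Put $z=\cos r$ if $\kappa=1$ and $z=1$ otherwise. The identity
$$\Big(\frac\sigma m\Big)'=\sigma\Big(1+\frac1{(N-1)(\mathrm{sn}')^2}\Big)$$
gives $\sigma/m\le V\,(1+\frac1{(N-1)z^2})$, that is,
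\begin{equation}\label{beta}
\ell'\le b:=\frac1{1+(N-1)z^2},\qquad\ell\ge\frac{1-b}m .
\end{equation}
If $z^2\ge1/2$, then $b\le2/N$. This proves (i) for $\kappa\le0$.

Let $\kappa=1$. The second inequality in \eqref{beta} reads $\ell\ge bz\sin r$. If $1/N\le z^2\le1/2$, then $Nz^2\ge1/(2b)$, and so $N\ell^2\ge b/4\ge\ell'/4$. At $z^2=1/N$ we have $b\ge1/2$, and therefore $N\ell^2\ge1/8$. Since $\ell$ is non-decreasing, $8N\ell^2\ge1\ge\ell'$ whenever $z^2\le1/N$. This proves (i).

For $r\le1$, the function $m(r)$ is comparable to $N/r$ and $1-b\ge c$. This gives the first part of (ii). The second part follows by integrating $ds=dr/\ell$.

If $\kappa=-1$, then $\ell\le1/m\le1/(N-1)$. If $\kappa=1$, then
$$\ell\le\int_0^{\pi/2}\cos^{N-1}x\,dx\le\int_0^\infty e^{-(N-1)x^2/2}\,dx\le\sqrt{\pi/N}.$$
Both bounds imply (iii).
\end{proof}

Let $f\ge0$ be bounded with bounded support, and set
$$A_rf(x):=\frac1{V(r)}\int_{B(x,r)}f\,d\mu,\qquad A(s):=A_{r(s)}f .$$
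Since $e^sA(s)$ is non-decreasing in $s$,
\begin{equation}\label{mono}
A(s)\le e\,A(\tau)\qquad\text{for }s\le\tau\le s+1 .
\end{equation}
The kernel of $A_r$ is symmetric. Hence \eqref{vol} and Schur's test give
\begin{equation}\label{schur}
\|A_rf\|_p\le\|f\|_p\qquad\text{for }r>\rho,\ 1\le p\le\infty .
\end{equation}
The next lemma is the precise form of \eqref{telegraph}.

\begin{lem}\label{epd}
For every $0\le\zeta\in C_c^\infty((-\infty,s_\ast))$,
$$\Delta\int\ell(r(\tau))^2\zeta(\tau)A(\tau)\,d\tau\ \ge\ \int(\zeta''-\zeta')(\tau)A(\tau)\,d\tau .$$
\end{lem}
\begin{proof}
The two integrals equal $\int_Xk(d(\cdot,y))f(y)\,d\mu(y)$ and $\int_X\tilde k(d(\cdot,y))f(y)\,d\mu(y)$, where
$$k(r)=\int_{s(r)}^{s_\ast}\ell(r(\tau))^2\zeta(\tau)e^{-\tau}\,d\tau,\qquad
\tilde k(r)=\int_{s(r)}^{s_\ast}(\zeta''-\zeta')e^{-\tau}\,d\tau=-\frac{\zeta'(s(r))}{V(r)} .$$
The function $k$ is smooth, constant near $0$ and compactly supported in $[0,r_\ast)$. Moreover $k'=-\ell\zeta(s)/V=-\zeta(s)/\sigma\le0$. Hence
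$$k''+mk'=\frac{(\sigma k')'}\sigma=-\frac{\zeta'(s)}{\ell\sigma}=\tilde k .$$
Apply Theorem \ref{lap}, multiply by $f(y)$ and integrate in $y$.
\end{proof}

\section{Subsolutions of the heat equation}
\hskip\parindent In this section we use only \eqref{stein} and Theorem \ref{mr}. Fix $p\in(1,\infty)$. Let $a:\rr\to(0,\infty)$ be Lipschitz, non-decreasing and constant near $-\infty$ and near $+\infty$. Put
$$\alpha:=(\log a)',\qquad t(s):=\int_0^sa,\qquad H_{s,\tau}:=H_{t(s)-t(\tau)}\quad(\tau\le s).$$

\begin{prop}\label{sub}
Let $B,F,E:\rr\to L^p(X)$ be Lipschitz maps such that $B,F,\partial_sF$ and $E$ belong to $L^1(\rr;L^p(X))$. Assume that $B\ge0$, $E\ge0$ and
\begin{equation}\label{subeq}
a\Delta B\ge\partial_sB-\partial_sF-E\qquad\text{for a.e. }s .
\end{equation}
Set $\Lambda:=\int_\rr\|E(s)\|_p\,ds$. Then there is $v\in W^{1,p}(\rr;L^p(X))$, $v\ge0$, such that

{\rm (i)} $\|\sup_sv(s)\|_p\le C_p\Lambda$;

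{\rm (ii)} $\tn B-v\tn\le L_p\tn F\tn+\Lambda$;

{\rm (iii)} $\tn\partial_sv\tn\le(L_p+1)\big(\tn E\tn+\Lambda+\|\alpha\|_{L^p(\rr)}\Lambda\big)$.
\end{prop}
\begin{proof}
\emph{Step 1: removing $F$.} Let
$$W(s):=\int_{-\infty}^sH_{s,\tau}\,\partial_\tau F(\tau)\,d\tau .$$
Regard $F$ and $W$ as functions of $t=t(s)$. Then $W$ is the $t$-derivative of $y(t)=\int_0^\infty H_\tau F(t-\tau)\,d\tau$. By Theorem \ref{mr},
$$\int_{-\infty}^T\|W\|_p^p\,dt\le L_p^p\int_{-\infty}^T\|F\|_p^p\,dt\qquad\text{for all }T\in(-\infty,\infty].$$
Now $ds=dt/a$. The weight $1/a$ is non-increasing, so it is a superposition of indicator functions of intervals $(-\infty,T)$. Therefore
\begin{equation}\label{W}
\tn W\tn\le L_p\tn F\tn .
\end{equation}

By \eqref{subeq}, for a.e. $\tau<s$,
$$\partial_\tau\big[H_{s,\tau}B(\tau)\big]=H_{s,\tau}\partial_\tau B-a(\tau)\Delta H_{s,\tau}B\le H_{s,\tau}(\partial_\tau F+E).$$
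Hence $U:=B-W$ satisfies
\begin{equation}\label{U}
U(s)\le H_{s,s'}U(s')+\int_{s'}^sH_{s,\tau}E(\tau)\,d\tau\qquad(s'<s).
\end{equation}
Let $u:=\max\{U,0\}$. Since $B\ge0$,
\begin{equation}\label{Bu}
|B-u|\le|W| .
\end{equation}
In particular $u\in L^p(\rr\times X)$.

\emph{Step 2: a regular majorant.} Define
$$v(s):=\int_{-\infty}^se^{\tau-s}H_{s,\tau}(u+E)(\tau)\,d\tau .$$
Then $v$ is continuous, belongs to $L^p(\rr\times X)$, and tends to $0$ in $L^p(X)$ as $s\to-\infty$. Multiplying \eqref{U} by $e^{s'-s}$ and integrating over $s'<s$, we get $U\le v$. As $v\ge0$, this gives
$$0\le u\le v .$$
By its definition, $v$ is a mild solution of
\begin{equation}\label{veq}
\partial_sv=a\Delta v+g,\qquad g:=E-(v-u).
\end{equation}
By Theorem \ref{mr}, applied in the variable $t$, it is a strong solution. Since $g\le E$,
$$v(s)\le\int_{-\infty}^sH_{s,\tau}E(\tau)\,d\tau\le\int_\rr H^\ast E(\tau)\,d\tau .$$
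The first inequality gives $\|v(s)\|_p\le\Lambda$ for all $s$. The second, together with \eqref{stein}, gives (i).

\emph{Step 3: the distance from $v$ to $u$.} The heat flow contracts $L^p(X)$, so $\int_Xv^{p-1}\Delta v\,d\mu\le0$. Hence \eqref{veq} yields
$$\frac1p\frac d{ds}\|v\|_p^p+\int_Xv^{p-1}(v-u)\,d\mu\le\int_Xv^{p-1}E\,d\mu\le\Lambda^{p-1}\|E\|_p .$$
Integrate in $s$ and use $0\le v-u\le v$. We obtain
\begin{equation}\label{vu}
\tn v-u\tn\le\Lambda .
\end{equation}
Now (ii) follows from \eqref{W}, \eqref{Bu} and \eqref{vu}.

\emph{Step 4: the time derivative.} As a function of $t$, the map $y:=a^{1/p'}v$ satisfies
$$\partial_ty=a^{-1/p}\Big(\partial_sv+\frac{\alpha v}{p'}\Big),\qquad
\partial_ty-\Delta y=a^{-1/p}\Big(g+\frac{\alpha v}{p'}\Big).$$
Since $dt=a\,ds$, Theorem \ref{mr} gives
$$\tn\partial_sv+\alpha v/p'\tn\le L_p\tn g+\alpha v/p'\tn .$$
We have $\tn\alpha v\tn\le\|\alpha\|_{L^p(\rr)}\Lambda$, and $\tn g\tn\le\tn E\tn+\Lambda$ by \eqref{vu}. This proves (iii).
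\end{proof}

\section{The maximal inequality}
\hskip\parindent Throughout this section $(X,d,\mu)$ satisfies the assumptions of Theorem \ref{main}. By monotone convergence, it suffices to consider bounded functions $f\ge0$ with bounded support. We first treat ranges of radii on which $\ell$ changes by at most a power of $N$.

\begin{prop}\label{local}
Let $1<p\le2$ and $\gamma\ge1$. Let $\rho<r_1<r_2<r_\ast$ satisfy
$$s(r_2)+2<s_\ast,\qquad\ell(r_2)\le N^\gamma\ell(r_1).$$
Then $\|\sup_{r_1\le r\le r_2}A_rf\|_p\le C_{p,\gamma}\|f\|_p$.
\end{prop}
\begin{proof}
Assume that $\|f\|_p=1$. Write $s_i=s(r_i)$ and $I=[s_1-1,s_2+2]$. By \eqref{mono} and \eqref{schur},
\begin{equation}\label{Anorm}
\|A(\tau)\|_p\le e\qquad(\tau\in I).
\end{equation}

\emph{Step 1: the coefficient.} Let $a(s):=\ell(r(s))^2$ on $I$, and extend $a$ continuously to $\rr$ by constants. In the interior of $I$ we have $\alpha=(\log a)'=2\ell'(r(s))$. By Lemma \ref{model}, almost everywhere on $\rr$,
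\begin{equation}\label{alpha}
0\le\alpha\le\min\Big\{2,\ \frac4N+16\kappa_+Na\Big\},\qquad\kappa_+Na\le\pi .
\end{equation}
In particular $\sup a\le e^6N^{2\gamma}\inf a$. Since $\alpha\,ds=d\log a$ and $0<p-1\le1$,
\begin{equation}\label{alphap}
\int_\rr\alpha^p\,ds\le\Big(\frac4N\Big)^{p-1}(6+2\gamma\log N)+\frac{(16\pi)^{p-1}}{p-1}\le C_{p,\gamma}.
\end{equation}

We also claim that
\begin{equation}\label{temper}
a(s+\tau)\le C_\gamma(1+\tau)^{2\gamma}a(s)\qquad(s\in\rr,\ \tau\ge0).
\end{equation}
For $\tau\ge N$ this follows from the bound on $\sup a/\inf a$. Let $\tau\le N$. By \eqref{alpha}, $(1/a)'\ge-\frac4N(1/a)-16\kappa_+N$. Gronwall's inequality gives
$$\frac1{a(s)}\le e^4\Big(\frac1{a(s+\tau)}+16\kappa_+N\tau\Big)\le\frac{e^4(1+16\pi\tau)}{a(s+\tau)},$$
which proves \eqref{temper}.

Using \eqref{alphap}, \eqref{temper} and the inequality $|x-1|\le\max\{x,1\}|\log x|$, we find
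\begin{equation}\label{ratio}
\Big(\int_\rr\Big|\frac{a(s-\tau)}{a(s)}-1\Big|^pds\Big)^{1/p}\le C_{p,\gamma}(1+|\tau|)^{2\gamma+1}\qquad(\tau\in\rr).
\end{equation}

\emph{Step 2: a band-limited average.} Fix, once and for all, Schwartz functions $\psi_1$ and $\phi_1$ on $\rr$ such that
$$\psi_1\ge0,\qquad\psi_1(0)>0,\qquad\operatorname{supp}\widehat\psi_1\subset[-1,1],\qquad\widehat\phi_1=1\text{ on }[-1,1].$$
Let $h:=1+2L_p\|\phi_1'\|_{L^1(\rr)}$, and set $\psi:=h^{-1}\psi_1(\cdot/h)$ and $\phi:=h^{-1}\phi_1(\cdot/h)$. These functions depend only on $p$, and
\begin{equation}\label{phi}
\phi\ast\psi=\psi,\qquad L_p\|\phi'\|_{L^1(\rr)}\le\tfrac12 .
\end{equation}
Choose a smooth $\chi:\rr\to[0,1]$ supported in $I$, with $\chi=1$ on $[s_1,s_2+1]$ and $\int(|\chi'|+|\chi''|)\le C$. Define
\begin{align*}
G(s)&:=\int\psi(s-\tau)\chi(\tau)A(\tau)\,d\tau,\\
B(s)&:=\int\psi(s-\tau)\chi(\tau)\frac{a(\tau)}{a(s)}A(\tau)\,d\tau,\\
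E(s)&:=\int\Big(2|\psi'(s-\tau)|\,|\chi'(\tau)|+\psi(s-\tau)\,|\chi'(\tau)-\chi''(\tau)|\Big)A(\tau)\,d\tau,
\end{align*}
and $F:=B-G-\partial_sG$. These maps are Lipschitz with values in $L^p(X)$, and they and their derivatives decay rapidly in $s$. By \eqref{Anorm}, \eqref{ratio} and Minkowski's inequality,
\begin{equation}\label{errors}
\tn B-G\tn\le C_{p,\gamma},\qquad\tn E\tn+\int_\rr\|E(s)\|_p\,ds\le C_p .
\end{equation}

For fixed $s$, take $\zeta(\tau)=\psi(s-\tau)\chi(\tau)$ in Lemma \ref{epd}. Then
$$\zeta''-\zeta'=(\psi''+\psi')(s-\tau)\,\chi-2\psi'(s-\tau)\,\chi'-\psi(s-\tau)\,(\chi'-\chi''),$$
and therefore
$$a\Delta B\ge\partial_s^2G+\partial_sG-E=\partial_sB-\partial_sF-E .$$

\emph{Step 3: absorption.} Let $v$ be given by Proposition \ref{sub}. By \eqref{alphap} and \eqref{errors},
\begin{equation}\label{three}
\|\sup_sv(s)\|_p+\tn\partial_sv\tn\le C_{p,\gamma},\qquad\tn G-v\tn\le L_p\tn\partial_sG\tn+C_{p,\gamma}.
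\end{equation}
By \eqref{phi} we have $G=\phi\ast G$, with convolution in $s$. Thus
$$\partial_sG=\phi'\ast(G-v)+\phi\ast\partial_sv .$$
Combining this with \eqref{phi} and \eqref{three} gives
$$\tn\partial_sG\tn\le\tfrac12\tn\partial_sG\tn+C_{p,\gamma}.$$
The left side is finite, so it is at most $C_{p,\gamma}$. Hence $w:=G-v$ satisfies $\tn w\tn+\tn\partial_sw\tn\le C_{p,\gamma}$.

For $\mu$-a.e. $x$ we have $\sup_s|w(s,x)|^p\le p\int_\rr|w|^{p-1}|\partial_sw|\,ds$. Integrating in $x$ and using \eqref{three} once more, we obtain
$$\|\sup_sG(s)\|_p\le C_{p,\gamma}.$$

Finally, let $s\in[s_1,s_2]$. Then $\chi=1$ on $[s,s+1]$, so \eqref{mono} gives
$$G(s)\ge e^{-1}A(s)\int_{-1}^0\psi=c_pA(s),\qquad c_p>0 .$$
This completes the proof.
\end{proof}

We next combine infinitely many such ranges by means of the Harnack inequality. Let $R:=C_1N^2$, with $C_1$ as in Lemma \ref{exit}, and set
$$M_0f:=\sup_{\rho<r\le1/R}A_rf .$$
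A supremum over the empty set is understood to be $0$.

\begin{prop}\label{small}
For $1<p\le2$ and $\lambda>0$, we have $\mu(\{M_0f>\lambda\})\le C_p\lambda^{-p}\|f\|_p^p$.
\end{prop}
\begin{proof}
For $k\ge1$, let $M_kf$ be the supremum of $A_rf$ over all $r>\rho$ with $R^{-k-1}<r\le R^{-k}$. By Lemma \ref{model}(ii), $\ell$ changes on this range by a factor of at most $CR\le N^\gamma$, where $\gamma$ is an absolute constant. If $\kappa=1$, then $1/R\le1/4$, and the convexity of $V^{1/2}$ on $(0,\pi/4)$ is not needed to compare $V(1/4)$ with $V(\pi/2)$: since $\sin^{N-2}$ is non-decreasing on $(0,\pi/2)$,
$$\frac{V(1/4)}{V(\pi/2)}\le1-\cos\frac14<e^{-2}.$$
Thus Proposition \ref{local} applies and gives
\begin{equation}\label{Mk}
\|M_kf\|_p\le C_p\|f\|_p\qquad(k\ge1).
\end{equation}

Put $t_k:=R^{-2k}$ and define the stopping index
$$n(y):=\inf\{k\ge1:\ H_{t_k}f(y)>\lambda\}\in\{1,2,\dots\}\cup\{\infty\}.$$
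The functions $f_k:=f\mathbf 1_{\{n=k\}}$ have disjoint supports. Fix $x$ with $H^\ast f(x)\le\lambda/2$, and fix $r>\rho$ with $R^{-k-1}<r\le R^{-k}$.

First, $n(y)\ge k$ for every $y\in B(x,r)$. Indeed, let $1\le j\le k-1$. Then $d(x,y)^2\le t_j/R^2$, and $R\ge N^2\ge4$. Theorem \ref{harnack}, applied with the times $t_j$ and $(1+1/N)t_j$, gives
$$H_{t_j}f(y)\le e^{1/2}\exp\Big\{\frac{e^{1/6}N}{4R^2}\Big\}H^\ast f(x)\le2H^\ast f(x)\le\lambda .$$

Next, let $g:=f\mathbf 1_{\{n\ge k+3\}}\mathbf 1_{B(x,r)}$, $t:=t_{k+2}$ and $B':=B(x,r+r/N)$. Wherever $g>0$ we have $H_tg\le H_tf\le\lambda$. Hence
$$\|H_{t/2}g\|_2^2=\int_Xg\,H_tg\,d\mu\le\lambda\int_Xg\,d\mu .$$
By Lemma \ref{exit} with $\delta=r/N$, we have $H_{t/2}\mathbf 1_{B'}\ge1-C_1N^3/(2R^2)\ge1/2$ on $B(x,r)$. Therefore
$$\frac12\int_Xg\,d\mu\le\int_{B'}H_{t/2}g\,d\mu\le\Big(\mu(B')\,\lambda\int_Xg\,d\mu\Big)^{1/2}.$$
By \eqref{vol} and Lemma \ref{model}(ii), it follows that
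$$\int_Xg\,d\mu\le4\lambda V(r+r/N)\le C_2\lambda V(r),$$
where $C_2$ is an absolute constant.

These two observations show that
$$A_rf(x)\le C_2\lambda+M_k(f_k+f_{k+1}+f_{k+2})(x).$$
By \eqref{stein} and \eqref{Mk}, we conclude that
\begin{align*}
\mu(\{M_0f>(C_2+1)\lambda\})&\le\mu(\{H^\ast f>\lambda/2\})+\lambda^{-p}\sum_{k\ge1}\|M_k(f_k+f_{k+1}+f_{k+2})\|_p^p\\
&\le C_p\lambda^{-p}\|f\|_p^p .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{schur}, the operator in \eqref{maxineq} has norm at most $1$ on $L^\infty(X)$. By the Marcinkiewicz interpolation theorem, it suffices to prove that it is of weak type $(p,p)$, with a constant $C_p$, for each $p\in(1,2]$. The radii $r\le1/R$ are covered by Proposition \ref{small}.

Let $\kappa=0$. For each $\epsilon>0$ the space $(X,\epsilon d,\epsilon^N\mu)$ satisfies the same assumptions, with $\epsilon\rho$ in place of $\rho$. Thus Proposition \ref{small} covers the radii $r\le1/(\epsilon R)$, and we let $\epsilon\to0$.

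Let $\kappa=\pm1$. By Lemma \ref{model}, $\ell(1/R)\ge cN^{-3}$ and $\ell\le2$. Hence Proposition \ref{local} applies, with an absolute constant $\gamma$, to every interval $[r_1,r_2]$ such that $r_1>\max\{\rho,1/R\}$ and $s(r_2)+2<s_\ast$. If $\kappa=-1$, these intervals exhaust the remaining radii.

If $\kappa=1$, we are left with the radii for which $V(r)\ge e^{-2}V(\pi/2)=V(\pi)/(2e^2)$. Since $\mu(X)\le V(\pi)$ by \eqref{vol}, for these radii
$$A_rf\le\frac{2e^2}{\mu(X)}\int_Xf\,d\mu .$$
The right side has $L^p$ norm at most $2e^2\|f\|_p$. This finishes the proof.
\end{proof}

\section{Spaces with maximal volume growth}
\hskip\parindent We now return to the Hardy--Littlewood operator $M$.

\begin{proof}[Proof of Corollary \ref{cor1}]
Since $\mu=\mathcal H^N$, the bound \eqref{vol} holds with $\rho=0$ by \cite{dg18}. By the Bishop--Gromov inequality, $\mu(B(x,r))/V(r)$ is non-increasing in $r$. Its limit as $r\to\infty$ does not depend on $x$, and it is at least $\theta$ in both cases. Hence $\mu(B(x,r))\ge\theta V(r)$ for all $x$ and $r$. By H\"older's inequality,
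$$Mf\le\big(M(|f|^q)\big)^{1/q}\le\theta^{-1/q}\Big(\sup_{r>0}A_r(|f|^q)\Big)^{1/q}.$$
It remains to apply Theorem \ref{main} with the exponent $p/q>1$.
\end{proof}

\begin{rem}\rm
The same argument gives a local statement on any $RCD(K,N)$ space, collapsed or not. Suppose that, for some $0<\rho<\rho'$ and $\Theta>0$,
$$\mu(B(x,\rho))\le\Theta V(\rho),\qquad\mu(B(x,\rho'))\ge\theta\,\Theta V(\rho')\qquad\text{for all }x\in X.$$
Then the Hardy--Littlewood operator over the radii $r\in(\rho,\rho']$ has norm at most $C_{p,q}\theta^{-1/q}$ on $L^p(X)$. To see this, apply the Bishop--Gromov inequality and Theorem \ref{main} to $\mu/\Theta$.
\end{rem}

\begin{rem}\label{ball}\rm
The volume assumption in Corollary \ref{cor1} cannot be dropped. The following example is of the kind found by Aldaz \cite{a07}; see also Criado and Sj\"ogren \cite{cs14}. Let $X$ be the closed unit ball of $\rr^N$ with Lebesgue measure, which is a non-collapsed $RCD(0,N)$ space, and let $f=\mathbf 1_{\{|y|<1/2\}}$.

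For $x\in X$ take $r^2=|x|^2+1/4$. Then $B(x,r)=\{y\in X:\ |y|^2-2x\cdot y<1/4\}$ contains half of the ball $\{|y|<1/2\}$. Moreover, each $y\in B(x,r)$ satisfies
$$\Big|y-\frac38x\Big|^2=\frac58|y|^2+\frac38\big(|y|^2-2x\cdot y\big)+\frac9{64}|x|^2\le\frac{55}{64}.$$
Thus $Mf\ge\frac12(16/55)^{N/2}$ on $X$, and
$$\frac{\|Mf\|_p}{\|f\|_p}\ge\frac12\Big(\frac{16}{55}\,4^{1/p}\Big)^{N/2}.$$
This grows exponentially with $N$ when $1<p\le1.1$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{a07} J. M. Aldaz, Dimension dependency of the weak type $(1,1)$ bounds for maximal functions associated to finite radial measures, Bull. Lond. Math. Soc. 39 (2007), 203--208.

\bibitem{by26} F. Baudoin and G. Yang, Li--Yau inequalities on Dirichlet spaces, arXiv:2612.09973.

\bibitem{b86} J. Bourgain, On the $L^p$-bounds for maximal functions associated to convex bodies in $\rr^n$, Israel J. Math. 54 (1986), 257--265.

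\bibitem{c86} A. Carbery, An almost-orthogonality principle with applications to maximal functions associated to convex bodies, Bull. Amer. Math. Soc. 14 (1986), 269--273.

\bibitem{cy81} J. Cheeger and S.-T. Yau, A lower bound for the heat kernel, Comm. Pure Appl. Math. 34 (1981), 465--480.

\bibitem{cs14} A. Criado and P. Sj\"ogren, Bounds for maximal functions associated with rotational invariant measures in high dimensions, J. Geom. Anal. 24 (2014), 595--612.

\bibitem{dg18} G. De Philippis and N. Gigli, Non-collapsed spaces with Ricci curvature bounded from below, J. \'Ec. polytech. Math. 5 (2018), 613--650.

\bibitem{eks15} M. Erbar, K. Kuwada and K.-T. Sturm, On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces, Invent. Math. 201 (2015), 993--1071.

\bibitem{gm14} N. Garofalo and A. Mondino, Li--Yau and Harnack type inequalities in $RCD^\ast(K,N)$ metric measure spaces, Nonlinear Anal. 95 (2014), 721--734.

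\bibitem{g15} N. Gigli, On the differential structure of metric measure spaces and applications, Mem. Amer. Math. Soc. 236 (2015), no. 1113.

\bibitem{j15} R. Jiang, The Li--Yau inequality and heat kernels on metric measure spaces, J. Math. Pures Appl. 104 (2015), 29--57.

\bibitem{la87} D. Lamberton, \'Equations d'\'evolution lin\'eaires associ\'ees \`a des semi-groupes de contractions dans les espaces $L^p$, J. Funct. Anal. 72 (1987), 252--262.

\bibitem{l13} H.-Q. Li, Centered Hardy--Littlewood maximal function on hyperbolic spaces, $p>1$, preprint (2013).

\bibitem{ly86} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986), 153--201.

\bibitem{nt10} A. Naor and T. Tao, Random martingales and localization of maximal inequalities, J. Funct. Anal. 259 (2010), 731--779.

\bibitem{s70} E. M. Stein, Topics in Harmonic Analysis Related to the Littlewood--Paley Theory, Ann. of Math. Stud. 63, Princeton University Press, 1970.

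\bibitem{s82} E. M. Stein, The development of square functions in the work of A. Zygmund, Bull. Amer. Math. Soc. 7 (1982), 359--376.

\bibitem{ss83} E. M. Stein and J.-O. Str\"omberg, Behavior of maximal functions in $\rr^n$ for large $n$, Ark. Mat. 21 (1983), 259--269.

\bibitem{z05} J. Zienkiewicz, Estimates for the Hardy--Littlewood maximal function on the Heisenberg group, Colloq. Math. 103 (2005), 199--205.

\end{thebibliography}

\end{document}
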